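\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{dfn}{Definition}
\numberwithin{equation}{section}

\newcommand{\cp}{\mathbb{CP}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Sign}{Sign}

\begin{document}
\title[Nonlinear circle actions]{Nonlinear Hamiltonian circle actions\\ on complex projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n=8$ and every $n\geq 12$, we construct infinitely many Hamiltonian circle actions on the standard $\cp^n$ which are smoothly conjugate to one linear action, but pairwise non-conjugate by symplectomorphisms. Consequently $\Symp(\cp^n)$ has infinitely many conjugacy classes of maximal tori. We also find finite groups of isometries whose symplectic centralizers have infinitely many components. This gives a topological obstruction to the convergence of the mean curvature flow of symplectomorphisms.
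\end{abstract}
\maketitle

\section{Introduction}

Let $\omega$ be the Fubini--Study form on $\cp^n$, and let $\Symp(\cp^n)$ be the group of diffeomorphisms preserving it. Medo\v s and Wang \cite{mw} proved that the mean curvature flow of the graph carries every sufficiently pinched symplectomorphism to an element of $PU(n+1)$. Their theorem supports the idea that $PU(n+1)$ sits in $\Symp(\cp^n)$ as a maximal compact subgroup $K$ sits in a connected Lie group. In a Lie group, every compact subgroup is conjugate into $K$, and there is a deformation retraction onto $K$ which commutes with conjugation by $K$. The mean curvature flow has this symmetry, and is the natural candidate for such a retraction.

We show that both properties fail for $\Symp(\cp^n)$ in all large dimensions.

\begin{dfn}
A circle action on $\cp^n$ is linear if it is given by a homomorphism $S^1\to PU(n+1)$. Two actions $a_t$ and $a'_t$ are symplectically (respectively smoothly) conjugate if $a'_t=\Theta a_t\Theta^{-1}$ for all $t$, for some symplectomorphism (respectively diffeomorphism) $\Theta$.
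\end{dfn}

\begin{thm}\label{main}
Let $n=8$ or $n\geq 12$. There are infinitely many effective Hamiltonian circle actions on $(\cp^n,\omega)$ such that:

1) No two of them are symplectically conjugate, and none is symplectically conjugate to a linear action.

2) All of them are smoothly conjugate to a single linear action, which has $n+1$ fixed points.
\end{thm}

\begin{cor}\label{tori}
Let $n=8$ or $n\geq 12$.

1) $\Symp(\cp^n)$ has infinitely many conjugacy classes of maximal tori.

2) Some linear circle action on $\cp^n$ preserves infinitely many symplectic forms, each diffeomorphic to $\omega$, no two of which are equivariantly diffeomorphic.

3) The actions of Theorem~\ref{main} preserve no integrable complex structure compatible with $\omega$.
\end{cor}

The actions are built from the symplectomorphisms of the next theorem, which live one dimension lower.

\begin{thm}\label{central}
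Let $m=7$ or $m\geq 11$. There are a finite cyclic group $G\subset PU(m+1)$ and infinitely many Hamiltonian diffeomorphisms of $\cp^m$ which lie in distinct path components of the centralizer of $G$ in $\Symp(\cp^m)$. None of these components contains an isometry.
\end{thm}

By uniqueness of solutions, the mean curvature flow preserves the property of commuting with $G$. Hence we obtain the following.

\begin{cor}
For the maps of Theorem~\ref{central}, the mean curvature flow of the graph cannot remain a smooth graph for all time and converge smoothly to the graph of an isometry. No deformation retraction of $\Symp(\cp^m)$, or of its identity component, onto $PU(m+1)$ commutes with conjugation by isometries.
\end{cor}

In low dimensions the analogy with Lie groups is accurate. For $n\leq 2$, the group $\Symp(\cp^n)$ retracts onto $PU(n+1)$ by Smale \cite{sm} and Gromov \cite{gr}, and its circle subgroups are conjugate to linear ones by Karshon \cite{ka} and Delzant \cite{de}. Pinsonnault \cite{pi} proved that a closed symplectic four-manifold has only finitely many symplectic conjugacy classes of maximal Hamiltonian tori. In higher dimensions, McDuff \cite{mc2} proved finiteness for toric actions when the symplectic class is integral.

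Nonlinear smooth circle actions on projective spaces go back to Petrie \cite{pe}. Hamiltonian actions on manifolds with the Betti numbers of $\cp^n$ are much more constrained; see Tolman \cite{to} and McDuff \cite{mc1}. To our knowledge, no nonlinear Hamiltonian circle action on $\cp^n$ was known. For recent work on related non-equivariant questions, see \cite{zh, sw}. We do not decide whether $\Symp(\cp^n)$ itself is connected.

Several ingredients are borrowed. The diffeomorphism of \S 3.1 rests on a trigonometric relation found by Ewing \cite{ew}. Schultz \cite{sc} realized such relations by actions on spheres; see also Browder and Petrie \cite{bp}. We prove the version that we need. The commutator of \S 3.2 is modelled on Milnor's plumbing pairing \cite{mi}. Exotic diffeomorphisms were used to produce symplectomorphisms by Dimitroglou Rizell and Evans \cite{dre}, and by Casals, Keating and Smith \cite{cks}.

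The argument has five steps.

Step 1. We construct a compactly supported $\Z/p$-equivariant diffeomorphism of a vector space which twists the normal bundle of the fixed line (\S 3.1).

Step 2. We lift it to the cotangent bundle in two transverse ways. The commutators of powers of these lifts are compactly supported symplectomorphisms with unbounded Atiyah--Singer invariants (\S 3.2).

Step 3. We implant them in $\cp^m$, equivariantly for a much larger cyclic group $G$. Their invariants are essentially supported on $\Z/p\subset G$. Symplectic isotopies and circle-equivariant maps contribute only rational functions of bounded degree, which cannot have such a support (\S 3.3).

Step 4. We cut a linear action on $\cp^{m+1}$ along a level of the moment map and reglue by these maps. The symplectic manifold does not change (\S 3.4).

Step 5. We use two invariant hyperplanes to turn a conjugacy between the resulting actions into a relation excluded by Step 3 (\S 3.5).

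\section{Preliminaries}

\subsection{The choice of weights}

Throughout, $m=n-1$, so that $m=7$ or $m\geq 11$.

\begin{lem}\label{trig}
There is a prime $p$ such that the order $s$ of $2$ modulo $p$ is odd and $7\leq 2s+1\leq m\leq p$. For $\theta=2\pi l/p$ with $0<l<p$,
\begin{equation}\label{ewing}
\sum_{j=0}^{s-1}\frac{1}{\sin 2^j\theta}=0,
\end{equation}
while $\sum_{j=0}^{s-1}\cos 2^j\theta/\sin^2 2^j\theta$ is nonzero for at least one such $\theta$.
\end{lem}

\begin{proof}
For $m=7$ take $p=7$. For $m\geq 11$ choose $s\equiv 1 \pmod 4$ with $s\geq5$ and $2s+1\leq m\leq 6s+1$. By the Bang--Zsigmondy theorem, $2$ has order $s$ modulo some prime $p$. Then $p\equiv1\pmod{2s}$. Also $2$ is a square modulo $p$, so $p\equiv\pm1\pmod 8$. This excludes $2s+1$ and $4s+1$, and thus $p\geq 6s+1$.

Since $1/\sin x=\cot(x/2)-\cot x$, the sum \eqref{ewing} equals $\cot(\theta/2)-\cot(2^s\theta/2)=0$. For the last claim, use $4\cos x/\sin^2x=\csc^2(x/2)-\sec^2(x/2)$ and the identities
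\[\sum_{l=1}^{p-1}\csc^2\frac{\pi l}{p}=\frac{p^2-1}{3},\qquad \sum_{l=1}^{p-1}\sec^2\frac{\pi l}{p}=p^2-1.\]
Summing the second expression of the lemma over all $l$ gives $-s(p^2-1)/6\neq0$.
\end{proof}

Write $\mu_k\subset S^1$ for the group of $k$-th roots of unity. Put $H=\mu_p$, and let $\C_a$ be the representation $t\mapsto t^a$ of $H$. Let $c=\lfloor (m-1)/2\rfloor$ and $a_j=2^{j-1}$ for $j\leq s$. As $s$ is odd, $-1$ is not a power of $2$ modulo $p$. As $m\leq p$, we can therefore choose $a_{s+1},\dots,a_c$, and a further integer $b$ if $m$ is even, so that $0,\pm a_1,\dots,\pm a_c,b$ are distinct modulo $p$. Set
\[W=\bigoplus_{j=1}^c\C_{a_j},\qquad V=\R\oplus W,\qquad E=T^*V\oplus Z,\]
where $Z=0$ for odd $m$ and $Z=\C_b$ for even $m$. As a unitary representation,
\[E=\C_0\oplus E',\qquad E'=\bigoplus_j(\C_{a_j}\oplus\C_{-a_j})\oplus Z.\]

Next choose positive integers $w_1,\dots,w_m$ such that:

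(i) $w_j\equiv6\pmod{15}$ for all $j$;

(ii) $w_1\equiv0\pmod p$, and $w_2,\dots,w_m$ are congruent to the weights of $E'$;

(iii) $|w_k-w_l|<w_j/2$ for all $j,k,l$, and $w_k+w_l\neq2w_j$ for $k\neq l$.

\noindent To obtain them, take a rapidly increasing solution of the congruences and add a large multiple of $15p$ to each term. Let $w_*=\max w_j$.

Let $\cR$ be the space of rational functions of $t$ which are bounded at infinity, and whose poles have multiplicity at most $m+1$ and lie at roots of unity of order at most $w_*$ and different from $p$. This space is finite dimensional, and its nonzero elements have a bounded number of zeros. Let
\[N=pN',\qquad G=\mu_N,\]
where $N'>2w_*$ is a prime with $N\equiv1\pmod5$. We take $N'$ so large that no nonzero element of $\cR$ vanishes on $G\setminus H$. We regard $\cR$ as a space of functions on $G\setminus\{1\}$. Then
\begin{equation}\label{support}
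\text{no nonzero function supported on $H\setminus\{1\}$ belongs to $\cR$.}
\end{equation}

Let $X=\cp^m$, with the two circle actions
\begin{align*}
A_0(t)[z]&=[z_0:t^{w_1}z_1:\dots:t^{w_m}z_m],\\
A_1(t)[z]&=[t^Nz_0:t^{w_1}z_1:\dots:t^{w_m}z_m].
\end{align*}
They restrict to the same action of $G$. Denote the coordinate points by $e_0,\dots,e_m$, the line through $e_0$ and $e_j$ by $\ell_j$, and put $\ell=\ell_1$. Elements of $G\setminus H$ fix only the points $e_j$. Nontrivial elements of $H$ have fixed set
\[S=\ell\cup\{e_2,\dots,e_m\}.\]

\subsection{The Atiyah--Singer invariant}

Let $K$ be $H$ or $G$. Let $T$ be a closed oriented manifold of odd dimension with a free $K$-action. If $T$ bounds a compact oriented $K$-manifold $Y$, set
\[\sigma(T)(t)=\cL(t,Y)-\Sign(t,Y),\qquad t\in K\setminus\{1\}.\]
Here $\Sign(t,Y)$ is the equivariant signature, which is bounded by the middle Betti number of $Y$. The term $\cL(t,Y)$ is the sum, over the components $F$ of the fixed set of $t$, of the contributions
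\begin{equation}\label{contribution}
\Big\langle L(F)\prod_j\coth\Big(x_j+\frac{i\theta_j}{2}\Big),[F]\Big\rangle.
\end{equation}
In this formula $L(F)$ is the Hirzebruch class, the $x_j$ are the Chern roots of the normal bundle, and the $e^{i\theta_j}$ are the corresponding eigenvalues of $t$. By the $G$-signature theorem, $\sigma(T)$ does not depend on $Y$ \cite[\S\S6, 7]{as}. Some multiple of $T$ always bounds, so $\sigma(T)$ is always defined. We shall use the expansion
\begin{equation}\label{expansion}
\coth\Big(x+\frac{i\theta}2\Big)=\coth\Big(\frac{i\theta}2\Big)\exp\Big(\frac{2i}{\sin\theta}\,x-\frac{2\cos\theta}{\sin^2\theta}\,x^2+\cdots\Big).
\end{equation}

For a component of the fixed set of a circle action, \eqref{contribution} is a rational function of $t$. The next lemma is essentially in \cite[\S7]{as}.

\begin{lem}\label{circle}
1) Let the circle act on a compact oriented even dimensional manifold $Y$. Let $F$ be a component of the fixed set of $t_0\in S^1$ which misses $\partial Y$. Then the sum of the contributions of the components of $Y^{S^1}$ lying in $F$ is regular at $t_0$, and its value there is the contribution of $F$.

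2) Let the circle act on a closed oriented $(2m+1)$-manifold $T$. If every isotropy group has order at most $w_*$ and prime to $p$, then $G$ acts freely and $\sigma(T)\in\cR$.
\end{lem}

\begin{proof}
Let $\nu$ be the normal bundle of $F$. Restrict the signature symbol to $TF$ and divide by $\lambda_{-1}(\nu\otimes\C)$, which is invertible in equivariant $K$-theory localized at $t_0$. The index of the quotient is a rational function regular at $t_0$, and its value there is the contribution of $F$. The fixed point formula \cite{ase}, applied on $F$, identifies this function with the sum in 1).

For 2), a theorem of Ossa \cite{os} states that some multiple of a closed oriented $S^1$-manifold without fixed points bounds an oriented $S^1$-manifold $Y$. The function $\Sign(t,Y)$ is constant, because the circle is connected. Each component of $Y^{S^1}$ contributes a polynomial of degree at most $m+1$ in functions of the form $(t^a+1)/(t^a-1)$. By 1), the total is regular at every $t_0$ which has no fixed point on $T$, and its value there is $\cL(t_0,Y)$.
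\end{proof}

\subsection{An invariant of equivariant diffeomorphisms}

Let $U$ be a compact oriented even dimensional manifold with a free $K$-action. Let $h$ be an equivariant diffeomorphism which is the identity near $\partial U$. Extend $h$ by the identity to the double $DU$, and define
\[\rho(h)=\sigma(\text{mapping torus of $h$ on $DU$}).\]
Below, $O(1)$ denotes a quantity bounded independently of the diffeomorphisms involved. The bound may depend on the data of \S2.1 and on the diffeomorphism types of the domains.

\begin{lem}\label{quasi}
We have $\rho(hh')=\rho(h)+\rho(h')+O(1)$. Enlarging $U$ changes $\rho(h)$ by $O(1)$. If $K=H$, the invariant of the induced map on $G\times_HU$ equals $[G:H]\rho(h)$ on $H\setminus\{1\}$ and vanishes on $G\setminus H$.
\end{lem}

\begin{proof}
For the first statement, use the $DU$-bundle over a pair of pants with monodromies $h$ and $h'$.

For the second, let $U\subset U'$. The mapping torus of $h$ on $U$, the product $U\times S^1$, and the product $\overline{DU'\setminus U}\times S^1$ all have boundary $\partial U\times S^1$. Multiply each by an interval, and attach the results to alternate sides of $\partial U\times S^1\times(\text{hexagon})$. This gives a bordism between the two mapping tori and $DU'\times S^1$.

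In both cases the action on the bordism is free, and its Betti numbers are bounded by the Wang and Mayer--Vietoris sequences. The last statement follows by inducing a null-bordism from $H$ to $G$.
\end{proof}

We also write $\rho(h)$ when the action is not free, provided that $h$ has compact support in the free part. It is then computed on the complement of a thin tubular neighborhood of the singular set, inside a large ball in the case of $E$.

Suppose that an equivariant diffeomorphism $h$ fixes a compact invariant set $\Gamma$ pointwise, with derivative the identity there. We can then \emph{straighten} $h$ along $\Gamma$. Using an invariant metric, write $h(x)=\exp_xv(x)$ near $\Gamma$. Within distance $\delta$ of $\Gamma$ we have $|v|=O(\delta^2)$ and $|\nabla v|=O(\delta)$. Let $\chi$ be an invariant cutoff function supported there, with $\chi=1$ near $\Gamma$ and $|d\chi|=O(1/\delta)$. For small $\delta$, the maps $\exp_x((1-u\chi)v)$, $0\leq u\leq1$, form an equivariant isotopy. It does not change the derivative along $\Gamma$, and it ends with a map which is the identity near $\Gamma$. When $h$ has derivative the identity along the singular set, $\rho(h)$ refers to the straightened map.

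A \emph{pseudo-isotopy} between diffeomorphisms of $U$ is a diffeomorphism of $U\times[0,1]$ which restricts to them at the two ends and is the identity near $\partial U\times[0,1]$.

Let $W'$ be a unitary representation of $H$, of complex dimension at least three and without trivial summand. Let $U=S(W')\times D^j$, with its standard stable framing. When $j=3$, let $p_1(h)\in\Q$ be the first Pontryagin class of the mapping torus of $h$ on $U$, relative to the product framing of its boundary. This number is additive in $h$.

\begin{lem}\label{finite}
Let $j=1$ or $3$. Consider a set of equivariant diffeomorphisms of $S(W')\times D^j$, each the identity near the boundary. Suppose that $\rho$ is bounded on this set and, if $j=3$, that $p_1$ vanishes on it. Then the set meets only finitely many equivariant pseudo-isotopy classes.
\end{lem}

The proof is given in the Appendix.

Finally, extend the actions of $H$ on $V$ and $E$ to orthogonal and unitary circle actions, respectively. Let $\mathcal D$ be one of the groups $\Diff_c(V)$ and $\Symp_c(E)$ of compactly supported maps. If $g\in\mathcal D$ commutes with $H$, its \emph{orbit loop} is the map $S^1/H\to\mathcal D$, $t\mapsto tgt^{-1}$.

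\begin{lem}\label{loop}
If such a $g$ is isotopic to the identity in $\mathcal D$, then the orbit loop of $g^p$ is homotopic to the constant loop at the identity.
\end{lem}

\begin{proof}
In a connected topological group, the pointwise $p$-th power of a loop is homotopic to the loop traversed $p$ times. Here the latter is $S^1\ni t\mapsto tgt^{-1}$, which is contracted by the isotopy of $g$.
\end{proof}

\section{Proof of Theorem 1}

\subsection{A diffeomorphism which twists the fixed line}

Let $\tau:\R\to[0,1]$ be smooth, equal to $0$ for $x\leq1/3$ and to $1$ for $x\geq2/3$. Let $\lambda(x)\in U(W)$ multiply the first $s$ summands of $W$ by $e^{2\pi i\tau(x)}$ and fix the others.

\begin{pro}\label{twist}
There are an integer $k\geq1$ and a smooth compactly supported family $\phi_z\in\Diff_c(V)$, $z\in Z$, such that:

1) $\phi_{tz}=t\phi_zt^{-1}$ for $t\in H$, and $\phi_z=\phi_0$ for $z$ near $0$;

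2) $\phi_0(x,w)=(x,\lambda(x)^kw)$ for $|w|\leq1$;

3) the family is homotopic to the identity family through compactly supported families, not required to be equivariant.
\end{pro}

\begin{proof}
Let $h(w,x)=(\lambda(x)w,x)$ on $S(W)\times[0,1]$. The mapping torus defining $\rho(h^k)$ is the sphere bundle of a sum of line bundles over a two-torus. For a suitable orientation, the first $s$ of them have degree $k$ and the others are trivial. It bounds the disc bundle, whose fixed set is the zero section. By \eqref{expansion} and \eqref{ewing}, the zero section contributes nothing. So $\rho(h^k)$ is bounded in $k$. By Lemma~\ref{finite}, some $h^k$ with $k\geq1$ is equivariantly pseudo-isotopic to the identity.

Make the pseudo-isotopy a product near its ends, and place it in the region $0\leq x\leq1$, $1\leq|w|\leq2$ of $V$. Extend it by the formula in 2) for $|w|\leq1$, and by the identity elsewhere. This gives an equivariant $\phi\in\Diff_c(V)$.

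Since $\dim V\geq7$, the group $\pi_0\Diff_c(V)$ is finite \cite{ce,km}. Taking a power of $\phi$ only changes $k$, so we may assume that $\phi$ is isotopic to the identity. This finishes the proof if $Z=0$.

Let $Z=\C_b$. After taking another power, Lemma~\ref{loop} lets us assume that the orbit loop of $\phi$ is contractible. Put $\phi_z=\phi$ near $0$, and follow an isotopy to the identity along the positive real axis. Equivariance defines the family on $p$ rays. The loop around a sector between consecutive rays is homotopic to a multiple of the orbit loop. So the family extends over one sector, and then equivariantly over $Z$.

Let $y\in\pi_2\Diff_c(V)$ be its class. Choose a family of class $-y$ supported in a small disc inside a sector. Multiply the family $\phi_z^p$ by the $p$ translates of this one under $H$. Each translate has class $-y$, since the action extends to the circle. The product satisfies 1), 2) and 3).
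\end{proof}

\subsection{Commutators of cotangent lifts}

\begin{pro}\label{local}
There are an infinite set $\mathcal N$ of positive integers, a nonzero function $R$ on $H\setminus\{1\}$, and $H$-equivariant maps $f_d\in\Symp_c(E)$, $d\in\mathcal N$, such that:

1) $f_d$ fixes $E^H$ pointwise, with derivative the identity there;

2) $\rho(f_d)=dR+O(1)$;

3) the orbit loop of $f_d$ is homotopic in $\Symp_c(E)$ to the constant loop at the identity;

4) $f_d$ is smoothly and equivariantly pseudo-isotopic to the identity, with compact support.
\end{pro}

\begin{proof}
\emph{Construction.} On $E=V\times V\times Z$ define
\begin{align*}
\Phi(q,\xi,z)&=\big(\phi_z(q),\,D\phi_z(q)^{-T}\xi,\,z\big),\\
\Psi(q,\xi,z)&=\big(D\phi_z(\xi)^{-T}q,\,\phi_z(\xi),\,z\big).
\end{align*}
Both maps are equivariant, and both are symplectic on each slice $T^*V\times\{z\}$. The support of $\Phi$ is bounded in $(q,z)$, and that of $\Psi$ is bounded in $(\xi,z)$. Their intersection $\Delta$ is therefore compact. The commutator
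\[u_d=\Phi^d\Psi\Phi^{-d}\Psi^{-1}\]
is supported in the compact set $\Delta\cup\Phi^d(\Delta)\cup\Psi(\Delta)$.

Both $\Phi$ and $\Psi$ fix the plane $E^H$ pointwise. On its normal space $W\oplus W\oplus Z$ they act by
\begin{equation}\label{normal}
\lambda(q)^k\oplus\lambda(q)^k\oplus1\qquad\text{and}\qquad\lambda(\xi)^k\oplus\lambda(\xi)^k\oplus1.
\end{equation}
These matrices commute, so $u_d$ satisfies 1). The homotopy of Proposition~\ref{twist}, 3) deforms $u_d$ to the identity, through compactly supported maps which are symplectic on each slice.

If $Z=0$, put $g_d=u_d$. Otherwise we correct $u_d$ by Moser's method. Let $\omega_V$ be the symplectic form of $T^*V$. Then $u_d^*\omega_V-\omega_V=d\alpha$, where
\[\alpha=K_1\,dx+K_2\,dy,\qquad z=x+iy,\]
and $K_1,K_2$ are, up to sign, the compactly supported Hamiltonians of $u_d^{-1}\partial_xu_d$ and $u_d^{-1}\partial_yu_d$. For large $C$, the forms
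\[\omega_V+v\,d\alpha+C\,dx\wedge dy,\qquad 0\leq v\leq1,\]
are symplectic. Compose $u_d$ with the Moser flow and conjugate by a dilation of $Z$. This gives an equivariant $g_d\in\Symp_c(E)$. Since $\alpha=0$ near $z=0$, the map $g_d$ is equivariantly isotopic to $u_d$ relative to a neighborhood of $E^H$. The construction applies to the whole deformation of $u_d$ with a single $C$. So in both cases $g_d$ is isotopic to the identity in $\Symp_c(E)$.

\emph{The invariant.} Regard $V$ as an open hemisphere of the sphere $\widehat V$ of rays in $V\oplus\R$, on which $GL(V)$ acts smoothly. Let
\[Q=\widehat V\times\widehat V\times\widehat Z,\]
where $\widehat Z$ is a point or the Riemann sphere. Extend $\phi_z$ by the identity. The formulas for $\Phi$ and $\Psi$ then define equivariant diffeomorphisms of $Q$, and the commutator is still $u_d$, extended by the identity.

Let $Y_0$ be the $Q$-bundle over a torus with one hole whose monodromies are $\Phi^d$ and $\Psi$. The isotopies above identify $\partial Y_0$ with the mapping torus of the straightened $g_d$. Form $Y$ by gluing $Q\times D^2$ to $Y_0$ along a thin neighborhood of $Q^H\times S^1$ in their boundaries. Then $\partial Y$ is the manifold which defines $\rho(g_d)$ on $Q$, and the Betti numbers of $Y$ are bounded. Hence
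\[\rho(g_d)=\cL(\cdot,Y)+O(1).\]

The fixed set of $Y$ has a component $F=T^2\times T^2$ at $z=0$. If $Z\neq0$, there is a second four-torus at $z=\infty$, which has trivial normal bundle and contributes nothing. Let $\alpha_1,\alpha_2$ and $\beta_1,\beta_2$ be the standard degree one classes of the fiber and the base of $F$. By \eqref{normal}, for $j\leq s$ the part of the normal bundle of type $\C_{a_j}$ is a sum of two copies of a line bundle with Chern class
\[x=k\,(\pm d\,\alpha_1\beta_1\pm\alpha_2\beta_2).\]
The other parts are trivial, and $x^2[F]=\pm2k^2d$. The linear terms in \eqref{expansion} cancel by \eqref{ewing}. Thus $\cL(\cdot,Y)=dR_0$, where
\[R_0(e^{i\theta})=\pm8k^2\,\kappa(\theta)\sum_{j=0}^{s-1}\frac{\cos2^j\theta}{\sin^22^j\theta},\qquad\kappa(\theta)=\prod_{j=2}^m\coth\frac{iw_j\theta}2\neq0,\]
and the sign is independent of $d$. By Lemma~\ref{trig}, $R_0\neq0$. By Lemma~\ref{quasi}, the formula $\rho(g_d)=dR_0+O(1)$ also holds on $E$.

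\emph{The smooth classes.} For $j\leq s$, the real centralizer of $H$ in $GL(E')$ contains a copy of $U(2)$ acting on the two copies of $\C_{a_j}$. This copy is not contained in the symplectic group. A class in $\pi_3U(2)$ is represented by a compactly supported map $\R^2\times(0,1)\to U(2)$. Such a map defines an equivariant isotopy near $E^H$ which starts and ends at the identity. Extend it to a compactly supported equivariant isotopy of $E$, and follow the straightening of $g_d$ by it.

In the construction of $Y$, this changes the second Chern number of the $j$-th rank two bundle over $F$ by any prescribed integer. It does not change the first Chern class. We use this freedom to make $\mathrm{ch}_2$ vanish for each of these bundles, and call the resulting map $g_d'$. By \eqref{expansion} and \eqref{ewing}, we now have $\cL(\cdot,Y)=0$, so $\rho(g'_d)=O(1)$. Moreover, $p_1(Y)$ vanishes on the fixed set.

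After an equivariant isotopy in $E\setminus E^H$, all the $g'_d$ are supported in one copy of $U=S(E')\times D^3$. We claim that $p_1(g'_d)=0$. Use rational coefficients, and give $Q^H\times S^1\subset\partial Y_0$ the stable framing of $TY_0$ which comes from the standard one of $Q$. Since $H^3(Q)=H^4(Q)=0$, we have $H^4(Y_0)=0$. So the relative Pontryagin class in $H^4(Y_0,Q^H\times S^1)$ is the coboundary of a class in $H^3(Q^H\times S^1)$. That class is measured by the values of $p_1(Y)$ on the fixed components, and hence is zero.

The restriction of the relative class to $\partial Y_0$ is the image of $p_1(g'_d)$ under
\[H^3(U,\partial U)\longrightarrow H^3(Q,Q^H)\cong H^2(Q^H)\longrightarrow H^4(\partial Y_0,Q^H\times S^1).\]
The first map sends a generator to the fundamental class of the component at $z=0$. The second is the Wang homomorphism, which is injective because $g'_d$ fixes $Q^H$. This proves the claim.

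By Lemma~\ref{finite}, there is an infinite set $\mathcal N$ such that the maps $g_d$, $d\in\mathcal N$, are all equivariantly pseudo-isotopic with compact support. Fix $d_0\in\mathcal N$ and put
\[f_d=(g_dg_{d_0}^{-1})^p,\qquad R=pR_0.\]
Then 1) and 4) hold, 2) follows from Lemma~\ref{quasi}, and 3) follows from Lemma~\ref{loop}.
\end{proof}

These properties are preserved when $f_d$ is conjugated by a dilation of $E$. We may therefore make the supports of $f_d$, and of the deformations in 3) and 4), as small as we wish.

\subsection{Equivariant symplectomorphisms of $\cp^m$}

Choose $x_0\in\ell\setminus\{e_0,e_1\}$. Its stabilizer in $G$ is $H$, and $T_{x_0}X\cong E$. Fix a small ball $\mathbb B\subset E$ and an $H$-equivariant Darboux chart $\iota:\mathbb B\to\{z_0\neq0\}$ at $x_0$ whose translates under $G/H$ are disjoint. Let $\hat f_d$ be the $G$-equivariant symplectomorphism of $X$ which is induced by $f_d$ on these translates and is the identity elsewhere. It is symplectically isotopic to the identity, hence Hamiltonian. By Lemma~\ref{quasi} and \eqref{support},
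\begin{equation}\label{growth}
\rho(\hat f_d)=d\widehat R+O(1),\qquad\widehat R\notin\cR,
\end{equation}
where $\widehat R$ is $N'R$ extended by zero.

We next show that two other kinds of maps have invariants within bounded distance of $\cR$. For this we must keep some of the symplectic structure.

\begin{dfn}
A $G$-equivariant pseudo-isotopy of $X$ is admissible if it preserves each $e_j\times[0,1]$, and preserves the symplectic form on the normal bundle of $\ell\times[0,1]$ up to a positive function.
\end{dfn}

Admissible pseudo-isotopies can be composed, inverted and concatenated, and can be taken to be products near their ends.

\begin{pro}\label{pseudo}
If $h$ is the identity near $S$ and is admissibly pseudo-isotopic to the identity, then $\rho(h)\in\cR+O(1)$.
\end{pro}

\begin{proof}
Take the mapping torus of the pseudo-isotopy. Its two boundary components contain the same neighborhood of $S\times S^1$. Glue these neighborhoods together, and call the result $Y$. Its boundary is the manifold which defines $\rho(h)$, and its Betti numbers are bounded. It suffices to show that $\cL(\cdot,Y)\in\cR$.

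For $t\in G\setminus H$, the fixed set consists of two-tori $T_0,\dots,T_m$, one for each $e_i$. With $w_0=0$, the normal eigenvalues along $T_i$ are $t^{w_j-w_i}$, $j\neq i$. So $T_i$ contributes the value of a rational function $r_i(t)$, which is a polynomial of degree at most $m+1$ in the functions $(t^{w_j-w_i}+1)/(t^{w_j-w_i}-1)$. For $i\geq2$ we have $r_i\in\cR$, and $r_i$ also gives the contribution of $T_i$ on $H\setminus\{1\}$.

The remaining component $F$ of $Y^H$ contains $T_0$ and $T_1$. It is the mapping torus of a diffeomorphism of $\ell\times S^1$ which acts trivially on homology. Thus $H_2(F;\Q)$ has basis $[\ell],[T_0]$, with
\[\ell\cdot\ell=0,\qquad \ell\cdot T_0=1,\qquad T_0\cdot T_0=d_1\]
for some integer $d_1$. In particular $F$ has signature zero. Since $T_1\cdot\ell=1$ and $T_1\cdot T_0=0$, we have $[T_1]=[T_0]-d_1[\ell]$.

By admissibility, the normal bundle of $F$ has a $G$-invariant complex structure compatible with its conformal symplectic structure. The weights $w_2,\dots,w_m$ are distinct modulo $p$, so this bundle splits into $G$-invariant \emph{line} bundles $\nu_2,\dots,\nu_m$. Each $\nu_j$ has degree one on $\ell$; let $d_j$ be its degree on $T_0$. The integers $d_1,\dots,d_m$ now determine $r_0$, $r_1$ and the contribution of $F$.

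The same data occur in the projective bundle
\[\mathbb P\big(\mathcal O\oplus\mathcal O(d_1)\oplus\dots\oplus\mathcal O(d_m)\big)\longrightarrow\cp^1,\]
with $F$ replaced by $\mathbb P(\mathcal O\oplus\mathcal O(d_1))$ and $T_0,T_1$ replaced by its two coordinate sections. There the action extends to the circle by $A_0$. By Lemma~\ref{circle}, 1), the function $r_0+r_1$ is regular on $H\setminus\{1\}$ and equals the contribution of $F$ there. Hence $\cL(\cdot,Y)=\sum_ir_i\in\cR$.
\end{proof}

\begin{pro}\label{ends}
Let $h$ be a symplectomorphism of $X$ which commutes with $A_0$ or with $A_1$. Then $h$ is admissibly isotopic to a map $h'$ which is the identity near $S$ and satisfies $\rho(h')\in\cR+O(1)$.
\end{pro}

\begin{proof}
Let $A$ be the action in question, and put $w_0=0$ or $w_0=N$ accordingly. Let $\mathbb T\subset PU(m+1)$ be the diagonal torus and $\Gamma=\ell_1\cup\dots\cup\ell_m$.

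The map $h$ preserves the moment map of $A$, so it fixes each $e_j$. The generic stabilizer along $\ell_j$ has order $|w_j-w_0|$, and it acts on the normal coordinate lines with weights $w_k-w_j$, $k\neq0,j$. By (iii), these characters are non-real, pairwise distinct and pairwise non-conjugate. So $h$ preserves $\ell_j$, and its derivative preserves each normal coordinate line and acts on it by a rotation. On $\ell_j$ itself, $h$ rotates each orbit of $A$.

All these rotations are invariant under $A$. Together they define a smooth map $\ell_j/\mathbb T\to\mathbb T$, and the $m$ maps agree at $e_0$. The quotient $\Gamma/\mathbb T$ is a tree of edges in the moment simplex. So we can lift to the Lie algebra of $\mathbb T$ and extend to a smooth $\mathbb T$-invariant function $a:X\to\operatorname{Lie}\mathbb T$. The maps
\[x\mapsto\exp(v\,a(x))\cdot x,\qquad0\leq v\leq1,\]
form an admissible $A$-equivariant isotopy, whose last member agrees with $h$ to first order along $\Gamma$. Compose $h$ with the inverse isotopy and straighten along $\Gamma$. We obtain an $A$-equivariant $h'$ which is the identity near $\Gamma$.

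For small $\eta>0$, the map $h'$ is supported in the interior of
\[U=\Big\{\sum_{1\leq j<k}|z_jz_k|^2\geq\eta|z|^4\Big\},\]
whose diffeomorphism type does not depend on $\eta$. Each isotropy group of $A$ in $U$ has order dividing some $w_j-w_k$ with $1\leq j<k$. By Lemma~\ref{circle}, 2), the invariant of $h'$ on $U$ lies in $\cR$. Now apply Lemma~\ref{quasi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{central}]
An equivariant symplectic isotopy starting at the identity is admissible. Suppose that $\hat f_d$ and $\hat f_{d'}$ lie in the same component of the centralizer. Then Proposition~\ref{pseudo} and \eqref{growth} give
\begin{equation}\label{final}
(d-d')\widehat R\in\cR+O(1).
\end{equation}
Since $\widehat R\notin\cR$, this bounds $|d-d'|$. So the $\hat f_d$ meet infinitely many components. Only finitely many of them contain an isometry, because the centralizer of $G$ in $PU(m+1)$ is a compact Lie group.
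\end{proof}

\subsection{Construction of the circle actions}

Let $M=\cp^n$, with the linear action
\[t\cdot[y_0:y_1:z_1:\dots:z_m]=[y_0:t^Ny_1:t^{w_1}z_1:\dots:t^{w_m}z_m].\]
It is effective and has $n+1$ fixed points, on which its moment map takes distinct values. Put
\[D_0=\{y_1=0\},\quad D_1=\{y_0=0\},\quad B=D_0\cap D_1,\quad\Pi=\{z_2=\dots=z_m=0\}.\]
By our congruences, $D_0$, $D_1$ and $\Pi$ are the only positive dimensional components of the fixed sets of $\mu_3$, $\mu_5$ and $H$, respectively. The hyperplane $D_i$ is $X$ with the action $A_i$. For $I=[0,\pi/2]$, define the $G$-equivariant map
\[\varpi:X\times I\to M,\qquad\varpi([z],\vartheta)=[z_0\cos\vartheta:z_0\sin\vartheta:z_1:\dots:z_m].\]

The orbit $O$ of $\varpi(x_0,\pi/4)$ lies in $\Pi\setminus(D_0\cup D_1)$. Its stabilizer is $H$ and its symplectic slice is $E$. After shrinking $\mathbb B$, the local normal form identifies a neighborhood of $O$ with
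\begin{equation}\label{model}
(S^1\times_H\mathbb B)\times(-\epsilon,\epsilon),\qquad\omega=dr\wedge d\theta+\omega_E,
\end{equation}
where $r$ is the moment map up to a constant.

The map $\tilde f_d[\theta,e,r]=[\theta,f_d(e),r]$ is an equivariant symplectomorphism of this model. Cut $M$ along the level $r=0$ and reglue by $\tilde f_d$, extended by the identity. We obtain a Hamiltonian $S^1$-manifold $M_d$. It still contains $D_0$, $D_1$ and $\Pi$.

\begin{pro}\label{standard}
$M_d$ is symplectomorphic to $(\cp^n,\omega)$. It is also equivariantly diffeomorphic to $M$.
\end{pro}

\begin{proof}
Consider the bundle of groups over $S^1/H$ whose fibers are the groups $\Symp_c$ of the fibers of $S^1\times_HE$. A section $\theta\mapsto x_\theta$ defines a symplectomorphism
\[[\theta,e,r]\mapsto[\theta,x_\theta(e),r+K_\theta(e)]\]
of $(S^1\times_HE)\times\R$. Here $K_\theta$ is, up to sign, the compactly supported Hamiltonian of $x_\theta^{-1}\partial_\theta x_\theta$. The constant section $f_d$ gives $\tilde f_d$.

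The circle action on $E$ trivializes this bundle of groups, and turns the constant section into the orbit loop of $f_d$. By Proposition~\ref{local}, 3), the map $\tilde f_d$ is therefore isotopic to the identity through symplectomorphisms of the above form. This isotopy is generated by Hamiltonians which are independent of $r$ and compactly supported in $e$. Conjugating by a dilation of $E$ of ratio $\delta$ multiplies their supports by $\delta$ and the displacement in $r$ by $\delta^2$. So we may assume that the supports lie in $\mathbb B$ and the displacement is less than $\epsilon/4$.

Multiply the Hamiltonians by a function of $r$ which equals one for $|r|\leq\epsilon/2$ and has compact support in $(-\epsilon,\epsilon)$. The time one map is a symplectomorphism of $M$ which equals $\tilde f_d$ near the level $r=0$. Using it on one side of the cut, and the identity on the other, identifies $M_d$ with $M$ symplectically.

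For the second statement, use instead the equivariant diffeomorphism of $(S^1\times_H\mathbb B)\times[0,\epsilon/2]$ induced by the pseudo-isotopy of Proposition~\ref{local}, 4).
\end{proof}

\subsection{The actions are not conjugate}

\begin{pro}\label{distinct}
If $M_d$ and $M_{d'}$ are equivariantly symplectomorphic, then \eqref{final} holds.
\end{pro}

\begin{proof}
Let $\Theta:M_d\to M_{d'}$ be an equivariant symplectomorphism. It preserves $D_0$, $D_1$, $B$ and $\Pi$. Its restriction to $D_i$ is a symplectomorphism $h_i$ of $X$ commuting with $A_i$.

Call a map \emph{good} if it preserves the symplectic form on the normal bundle of the $H$-fixed stratum $\Pi$ up to a positive function. The map $\Theta$ is good. If the generating vector field of a good equivariant isotopy is multiplied by an invariant function, then its linearization on this normal bundle is multiplied by the same function. Good isotopies may therefore be cut off. We make two adjustments by such isotopies.

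First we move the cut. Besides the chart \eqref{model}, there is a second good equivariant chart around $O$, namely
\[[t,e,r]\mapsto t\cdot\varpi(\iota(e),\pi/4\pm r).\]
Rescaling $(e,r)$ deforms the germ of the transition map to a linear bundle map. The latter is given by an element of $GL(E^H\oplus\R)$ and an $H$-equivariant conformally symplectic map of $E'$. For one choice of the sign, it can be deformed to the identity through maps of the same kind. Extending this isotopy, we find a good equivariant diffeomorphism of $M$, supported near $O$, which carries one chart to the other near $O$.

We shrink $\mathbb B$ and $\epsilon$ accordingly, once and for all. Then $M_d$ is identified, by a good equivariant diffeomorphism, with the manifold obtained by cutting $M$ along $\vartheta=\pi/4$ and regluing by the map induced by $\hat f_d^{\,\pm1}$.

Second, we linearize $\Theta$ near $B$. Rescaling $(y_0,y_1)$ deforms its germ to its normal derivative, through good equivariant maps. After extending this isotopy, we may assume that $\Theta$ is a linear bundle map near $B$. The group $\mu_{15}$ fixes $B$, and it acts on the two normal lines by characters of orders $5$ and $3$. Hence this bundle map is complex linear and diagonal.

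Now blow up $B$, and then take the real oriented blow-up of the proper transforms of $D_0$ and $D_1$. For $M$ the result is $S^1\times_G(X\times I)$, with blow-down map $[t,x,\vartheta]\mapsto t\cdot\varpi(x,\vartheta)$. For $M_d$ the result is $S^1\times_GX_d$, where $X_d$ is $X\times I$ cut at $\pi/4$ and reglued by $\hat f_d^{\,\pm1}$. The map $\Theta$ lifts smoothly to the first blow-up because it is complex linear near $B$. It lifts to the second because it preserves the centers.

Since $X_d$ is simply connected, the lift can be written as
\[[t,x]\mapsto[t\,a(x),P(x)],\qquad a:X_d\to S^1,\quad P:X_d\to X_{d'}.\]
For $\gamma\in G$, there is $\gamma'\in G$ with $P(\gamma x)=\gamma'P(x)$ and $a(\gamma x)=a(x)\gamma/\gamma'$ for all $x$. Evaluating at a fixed point of $G$ shows that $\gamma'=\gamma$. So $P$ is $G$-equivariant. The same construction for $\Theta^{-1}$ shows that $P$ is a diffeomorphism. The normal bundle of $\ell\times I$ is the pull-back of the normal bundle of $\Pi$, so $P$ preserves its conformal symplectic structure.

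On the boundary component over $D_i$ we have
\[P(x)=A_i(a(x))^{-1}h_i(x).\]
The function $a^N$ on this component is the angle by which $\Theta$ rotates the trivial normal line bundle of the proper transform of $D_i$. By equivariance it is $A_i$-invariant, and hence so is $a$. Write $a=e^{i\psi}$ with $\psi$ real. The maps $x\mapsto A_i(e^{-iv\psi(x)})h_i(x)$, $0\leq v\leq1$, form an admissible isotopy from $h_i$ to this restriction of $P$.

Finally, identify $X_d$ with $X\times I$ by the identity on the lower half and by the gluing map on the upper half. Do the same for $X_{d'}$. Together with the isotopies just described, $P$ gives an admissible pseudo-isotopy from
\[h_0\qquad\text{to}\qquad\hat f_{d'}^{\,-\varepsilon}\,h_1\,\hat f_d^{\,\varepsilon},\]
for a sign $\varepsilon$. Replace $h_0$ and $h_1$ by the maps $h_0'$ and $h_1'$ of Proposition~\ref{ends}, and straighten $\hat f_d$ and $\hat f_{d'}$. Proposition~\ref{pseudo} and Lemma~\ref{quasi} give
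\[\varepsilon\big(\rho(\hat f_d)-\rho(\hat f_{d'})\big)+\rho(h_1')-\rho(h_0')\in\cR+O(1).\]
Now \eqref{final} follows from Proposition~\ref{ends} and \eqref{growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{standard}, each $M_d$ gives a Hamiltonian circle action on $(\cp^n,\omega)$ which is smoothly conjugate to the linear action on $M$. By Proposition~\ref{distinct}, two of them can be symplectically conjugate only if $|d-d'|$ is less than a fixed constant. So they represent infinitely many conjugacy classes. They all have the same weights at their fixed points, and a linear action is determined up to conjugacy by its weights at one fixed point. We discard the linear class, if it occurs.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{tori}]
A torus in $\Symp(\cp^n)$ has a fixed point, and its representation there is faithful. In particular its dimension is at most $n$, so every circle lies in a maximal torus. Also, a given torus receives only finitely many homomorphisms from $S^1$ whose weights at that point belong to a prescribed finite set. So each conjugacy class of maximal tori accounts for only finitely many of our actions. This proves 1).

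For 2), transport $\omega$ by the smooth conjugacies in Theorem~\ref{main}.

For 3), suppose that one of the actions preserves a compatible complex structure. By Hirzebruch--Kodaira \cite{hk} and Yau \cite{ya}, the resulting K\"ahler manifold is biholomorphic to $\cp^n$. We may choose the biholomorphism so that the action becomes linear. Two cohomologous invariant K\"ahler forms are equivariantly isotopic by Moser's method. So the action would be symplectically conjugate to a linear one.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma~\ref{finite}}

Let $L=S(W')/H$, a lens space of dimension $2q-1\geq5$. Let $\mathcal A$ be the group of pseudo-isotopy classes of diffeomorphisms of $L\times D^j$ relative to the boundary. Pseudo-isotopies lift equivariantly to $S(W')\times D^j$, so it suffices to prove finiteness in $\mathcal A$.

Let $\mathcal S$ be the smooth simple structure group of $L\times D^{j+1}$ relative to the boundary. Surgery theory \cite{wa, ww} provides exact sequences of groups
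\begin{gather*}
\mathcal S\longrightarrow\mathcal A\longrightarrow\pi_j\big(\operatorname{Map}(L,L),\mathrm{id}\big),\\
L^s_{2q+j+1}(\Z[H])\longrightarrow\mathcal S\longrightarrow[\Sigma^{j+1}L_+,\mathrm G/\mathrm O].
\end{gather*}
If $y\in\mathcal S$ maps to $h$, then the quotient of the mapping torus defining $\rho(h)$ is obtained from $L\times S^j\times S^1$ by replacing a copy of $L\times D^{j+1}$ with $y$. We use three facts about these sequences.

(a) The group $\pi_j\operatorname{Map}(L,L)$ is finite. By obstruction theory it is built from subquotients of the groups $H^i(L;\pi_{i+j}L)$. These are finite, since $L$ is a rational $(2q-1)$-sphere and $0<j<2q-1$.

(b) The group $[\Sigma^{j+1}L_+,\mathrm G/\mathrm O]$ is finitely generated, and Pontryagin classes identify it rationally with $\bigoplus_{i>0}H^{4i}(\Sigma^{j+1}L_+;\Q)$. So it is finite for $j=1$. For $j=3$ it has rank one, and it is detected modulo torsion by the invariant $p_1$ of the corresponding element of $\mathcal A$.

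(c) The index $2q+j+1$ is even. In even dimensions, the multisignature maps the Wall group to the representation ring of $H$ with finite kernel. The action of an element changes $\sigma$, up to sign, by the values of its multisignature on $H\setminus\{1\}$ \cite[Chapters 13A, 14E]{wa}. These values form a discrete group. They vanish exactly when the multisignature is a multiple of the regular representation, and such elements contain the image of $L_{2q+j+1}(\Z)$ with finite index. This last group acts by connected sum with homotopy spheres, hence through a finite group \cite{km}.

Suppose that our set met infinitely many classes. We pass three times to an infinite subset and multiply by the inverse of one of its members. These operations preserve the hypotheses, by Lemma~\ref{quasi} and the additivity of $p_1$. By (a), we may assume that all the classes come from $\mathcal S$. By (b), we may then assume that they come from the Wall group. Since $\rho$ is bounded, (c) allows us to assume that their multisignatures vanish on $H\setminus\{1\}$. By (c) again, there are only finitely many such classes. This contradiction proves the lemma. \qed

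\begin{thebibliography}{99}

\bibitem{ase} M. F. Atiyah and G. B. Segal, \emph{The index of elliptic operators: II}, Ann. of Math. 87 (1968), 531--545.

\bibitem{as} M. F. Atiyah and I. M. Singer, \emph{The index of elliptic operators: III}, Ann. of Math. 87 (1968), 546--604.

\bibitem{bp} W. Browder and T. Petrie, \emph{Diffeomorphisms of manifolds and semifree actions on homotopy spheres}, Bull. Amer. Math. Soc. 77 (1971), 160--163.

\bibitem{cks} R. Casals, A. Keating and I. Smith, \emph{Symplectomorphisms of exotic discs}, J. \'Ec. polytech. Math. 5 (2018), 289--316.

\bibitem{ce} J. Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES 39 (1970), 5--173.

\bibitem{de} T. Delzant, \emph{Hamiltoniens p\'eriodiques et images convexes de l'application moment}, Bull. Soc. Math. France 116 (1988), 315--339.

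\bibitem{dre} G. Dimitroglou Rizell and J. D. Evans, \emph{Exotic spheres and the topology of symplectomorphism groups}, J. Topol. 8 (2015), 586--602.

\bibitem{ew} J. Ewing, \emph{Spheres as fixed point sets}, Quart. J. Math. Oxford 27 (1976), 445--455.

\bibitem{gr} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.

\bibitem{hk} F. Hirzebruch and K. Kodaira, \emph{On the complex projective spaces}, J. Math. Pures Appl. 36 (1957), 201--216.

\bibitem{ka} Y. Karshon, \emph{Periodic Hamiltonian flows on four dimensional manifolds}, Mem. Amer. Math. Soc. 141 (1999), no. 672.

\bibitem{km} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres: I}, Ann. of Math. 77 (1963), 504--537.

\bibitem{mc1} D. McDuff, \emph{Some 6-dimensional Hamiltonian $S^1$-manifolds}, J. Topol. 2 (2009), 589--623.

\bibitem{mc2} D. McDuff, \emph{The topology of toric symplectic manifolds}, Geom. Topol. 15 (2011), 145--190.

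\bibitem{mw} I. Medo\v s and M.-T. Wang, \emph{Deforming symplectomorphisms of complex projective spaces by the mean curvature flow}, J. Differential Geom. 87 (2011); arXiv:0907.2567.

\bibitem{mi} J. Milnor, \emph{Differentiable structures on spheres}, Amer. J. Math. 81 (1959), 962--972.

\bibitem{os} E. Ossa, \emph{Fixpunktfreie $S^1$-Aktionen}, Math. Ann. 186 (1970), 45--52.

\bibitem{pe} T. Petrie, \emph{Smooth $S^1$ actions on homotopy complex projective spaces and related topics}, Bull. Amer. Math. Soc. 78 (1972), 105--153.

\bibitem{pi} M. Pinsonnault, \emph{Maximal compact tori in the Hamiltonian group of 4-dimensional symplectic manifolds}, J. Mod. Dyn. 2 (2008), 431--455.

\bibitem{sc} R. Schultz, \emph{Spherelike $G$-manifolds with exotic equivariant tangent bundles}, Studies in Algebraic Topology, Adv. Math. Suppl. Stud. 5, Academic Press, 1979, 1--38.

\bibitem{sm} S. Smale, \emph{Diffeomorphisms of the 2-sphere}, Proc. Amer. Math. Soc. 10 (1959), 621--626.

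\bibitem{sw} I. Smith and A. Ward, \emph{Mapping-space Gromov--Witten classes and the Fano variety of lines}, arXiv:2611.05324.

\bibitem{to} S. Tolman, \emph{On a symplectic generalization of Petrie's conjecture}, Trans. Amer. Math. Soc. 362 (2010), 3963--3996.

\bibitem{wa} C. T. C. Wall, \emph{Surgery on Compact Manifolds}, second edition, Amer. Math. Soc., 1999.

\bibitem{ww} M. Weiss and B. Williams, \emph{Automorphisms of manifolds}, Surveys on Surgery Theory, Vol. 2, Ann. of Math. Stud. 149, Princeton Univ. Press, 2001, 165--220.

\bibitem{ya} S.-T. Yau, \emph{Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. USA 74 (1977), 1798--1799.

\bibitem{zh} Z. Zhou, \emph{Symplectic $\mathbb{CP}^n$ recognition and filling rigidity via Rabinowitz Floer homology}, arXiv:2611.23833.

\end{thebibliography}

\end{document}
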